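\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{url}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}

\title[Perfect powers over totally real fields]{Perfect powers from progressions\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks

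\begin{document}

\begin{abstract}
Erd\H{o}s conjectured that a long product of consecutive terms of a primitive progression of positive integers is never a perfect power, and Xu recently proved this. We prove an analogue over every totally real number field $K$, uniformly in the exponent, in which the interval of indices becomes a box of algebraic integers. We also show that, for each large $k$, the Erd\H{o}s-Selfridge curves
\begin{align*}
y^\ell = x(x+1)\cdots(x+k-1), \qquad \ell\geq 2,
\end{align*}
together have only finitely many $K$-rational points with $y\neq 0$, and that nonconstant arithmetic progressions of like powers in $K$ have bounded length.

The proofs use no Frey curves and no level lowering. We rule out large exponents by lifting a solution to a Golod-Shafarevich tower of covers of the line, and comparing two auxiliary constructions from Diophantine approximation.
\end{abstract}

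\maketitle

\section{Introduction}

Erd\H{o}s and Selfridge \cite{ES} proved that a product of two or more consecutive positive integers is never a perfect power. Two extensions of their theorem have received much attention. The first asks for the rational points on the curve
\begin{align}\label{eq:ES}
y^\ell = x(x+1)\cdots(x+k-1), \qquad k,\ell\geq 2.
\end{align}
A conjecture of Sander \cite{San}, as corrected in \cite{BS16,Pra24}, predicts that every such point has $y=0$, apart from a short explicit list. The second concerns the equation
\begin{align}\label{eq:AP}
y^\ell = n(n+d)\cdots(n+(k-1)d), \qquad \gcd(n,d)=1.
\end{align}
Erd\H{o}s conjectured that \eqref{eq:AP} has no solution in positive integers with $\ell\geq 2$ once $k$ is large.

Bennett and Siksek bounded a prime exponent $\ell$ in terms of $k$, first for \eqref{eq:ES} \cite{BS16} (see also \cite{DP}) and then, when $k$ is large, for \eqref{eq:AP} \cite{BS20}. Pratt \cite{Pra24} combined a mass increment argument with Faltings's theorem to treat \eqref{eq:ES} for primes $\ell\nmid k$ with $5\leq\ell\leq(\log\log k)^{1/5}$, and later treated \eqref{eq:AP} for small exponents \cite{Pra26}. Very recently, Xu \cite{Xu} closed the gap between the two ranges, and so proved both conjectures for large $k$.

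In these works large exponents are handled with Frey curves. Xu's proof depends, in particular, on the theorem of Darmon and Merel \cite{DM} that $X^\ell+Y^\ell=2Z^\ell$ has only the obvious solutions. We know of no version of that theorem for a general totally real field. The difficulty is that the solution $(1,1,1)$ gives rise to an actual elliptic curve, which level lowering cannot exclude.

In this paper we treat large exponents by a different method, which works over any totally real field. Let $K$ be such a field, of degree $\nu$, and fix a $\Z$-basis $\theta_1,\ldots,\theta_\nu$ of its ring of integers $\OO_K$. The role of $\{0,1,\ldots,k-1\}$ is played by the box
\begin{align*}
\mathcal{B}_k=\{i_1\theta_1+\cdots+i_\nu\theta_\nu : i_j\in\Z,\ 0\leq i_j<k\}.
\end{align*}

\begin{theorem}\label{thm:box}
There is a constant $k_0$, depending only on $K$ and the basis, with the following property. Let $k\geq k_0$, and let $n,d\in\OO_K$ be coprime with $d\neq0$. If $n+\beta d$ is totally positive for every $\beta\in\mathcal{B}_k$, then
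\begin{align}\label{eq:box}
\prod_{\beta\in\mathcal{B}_k}(n+\beta d)=y^\ell
\end{align}
has no solution with $y\in K$ and $\ell\geq 2$.
\end{theorem}

The case $K=\Q$ is Erd\H{o}s's conjecture, and is due to Xu. For the original equations, considered over $K$, we obtain an analogue of the theorems of Bennett and Siksek.

\begin{theorem}\label{thm:ES}
Let $k\geq\exp(10^{10}\nu^2)$. Then \eqref{eq:ES} has only finitely many solutions $(x,y,\ell)$ with $x,y\in K$, $y\neq0$, and $\ell\geq2$. If $\ell$ is sufficiently large in terms of $K$ and $k$, then \eqref{eq:AP} has no solution in $\OO_K$ with $n,d$ coprime and $dy\neq0$.
\end{theorem}

Xarles \cite{Xar} bounded the length of a progression of $\ell$-th powers in a number field in terms of $\ell$ and the degree. Our substitute for the theorem of Darmon and Merel is a bound which does not involve $\ell$.

\begin{theorem}\label{thm:powers}
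There is a constant $k_1$, depending only on $K$, such that for no $\ell\geq2$ does $K$ contain a nonconstant arithmetic progression of $k_1$ nonzero $\ell$-th powers. This remains true if one asks only that the ratio of any two terms generate the $\ell$-th power of a fractional ideal.
\end{theorem}

All three results rest on one finiteness theorem. Call a pair $(S,B)$ \emph{admissible} if $S$ is a finite set of places of $K$ containing the archimedean ones, and $B$ is a finite subset of $K$ whose nonzero differences are $S$-units. Call $x\in K\setminus B$ an \emph{$\ell$-point} of $(S,B)$ if
\begin{align*}
\ell\mid\max(0,\ord_\fp(x-b))\qquad\text{for all } b\in B \text{ and all }\fp\notin S.
\end{align*}

\begin{theorem}\label{thm:main}
Let $(S,B)$ be admissible, with $|B|\geq10^9\nu|S|$. Then only finitely many $x\in K$ are $\ell$-points of $(S,B)$ for some $\ell\geq2$.
\end{theorem}

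For fixed $\ell$ this follows from Faltings's theorem, as in \cite{DG}; the point is that $\ell$ may vary. One may view Theorem \ref{thm:main} as a version of the Schinzel-Tijdeman theorem \cite{ST} for rational rather than integral points, under a condition like the one in Runge's method.

We note some limitations. The proofs of Theorems \ref{thm:box} and \ref{thm:powers} appeal to Faltings's theorem and give no values for $k_0$ and $k_1$. When $\nu>1$, we do not show that the exponent in Theorem \ref{thm:ES} is bounded independently of $k$, since the counting argument behind Theorem \ref{thm:box} needs a box of full dimension. Finally, Theorem \ref{thm:box} uses a quantitative form of Szemer\'edi's theorem from the recent preprint \cite{OAI}. The other three theorems are independent of that work.

The paper is organized as follows. Section \ref{sec:notation} contains notation, and section \ref{sec:outline} sketches the argument. In section \ref{sec:key} we state three key propositions and deduce Theorem \ref{thm:main} from them. The propositions are proved in sections \ref{sec:lower}, \ref{sec:tower}, and \ref{sec:degree}. Theorems \ref{thm:box}, \ref{thm:ES}, and \ref{thm:powers} are proved in section \ref{sec:applications}.

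\section{Notation}\label{sec:notation}

The totally real field $K$ is fixed throughout, and implied constants may always depend on it. We write $\Nm$ for the absolute norm and $G_E$ for the absolute Galois group of a field $E$. For $e\in\Z^r$ we put $\|e\|=\max|e_a|$ and $X^e=X_1^{e_1}\cdots X_r^{e_r}$.

If $v$ is a place of a number field $E$, then $|\cdot|_v$ extends the usual absolute value on $\Q_v$, and $n_v=[E_v:\Q_v]/[E:\Q]$. The height of $x\in E$ is $h(x)=\sum_vn_v\log^+|x|_v$, and the height of a nonzero vector $c$ is $h(c)=\sum_vn_v\log\|c\|_v$, where $\|c\|_v=\max_i|c_i|_v$.

When $\ell$ is a large prime we put $F=K(\mu_\ell)$ and $\Delta=\Gal(F/K)$. The cyclotomic character gives an isomorphism $\omega:\Delta\to\F_\ell^\times$. We write $S'$ for the union of $S$ and the places above $\ell$, and $G_{S'}$ for the Galois group of the maximal extension of $K$ unramified outside $S'$. We always write $s=|S|$, so that $\nu\leq s$ and $|S'|\leq2s$. The Frattini subgroup of a pro-$\ell$ group $G$ is $\Phi(G)$.

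Curves are smooth, projective, and geometrically connected. Let $D_v(a,\rho)$ be the open disc with center $a$ and radius $\rho$ in the completed algebraic closure of $E_v$. A cover $Y\to\PP^1$ \emph{splits} over a disc if the preimage of the disc is a disjoint union of analytic sections.

\section{Outline of the proofs}\label{sec:outline}

Suppose $x$ is an $\ell$-point of large height $h$, where $\ell$ is a large prime. After a translation we may assume that $0\in B$, and that almost all of the numerator of $x$ is the $\ell$-th power of an ideal. We prove incompatible lower and upper bounds for $h$.

For the lower bound, we take $\ell$-th roots of ratios of the numbers $1-x/b$. This gives a point $\tau$ of height $O(h/\ell)$ in a torus of dimension close to $|B|$. At each prime in the numerator of $x$, the point $\tau$ is very close to an $\ell$-torsion point. A determinant argument shows that a positive proportion of all the $\ell$-torsion points must occur. Hence the numerator has many prime factors, and $h\geq\ell^{|B|/2}$ (Proposition \ref{prop:lower}).

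For the upper bound we use only $O(s)$ of the points of $B$. We construct an infinite tower of covers of the line over $F$, branched at these points, in which $0$ splits completely and $x$ has a rational lift $P$ (Proposition \ref{prop:tower}). Towers with a split point go back to Frey, Kani, and V\"olklein \cite{FKV}, and Keller and Pagano \cite{KP} recently constructed such towers by the method of Golod and Shafarevich. Our new difficulty is that the class group of $F$ might impose a number of relations which grows with $\ell$, while the number of generators is fixed. We avoid this by counting generators only in even eigenspaces for $\Delta$. Since $K$ is totally real, these are controlled by the values of $\zeta_K$ at negative odd integers.

At each prime in the numerator of $x$, the point $P$ meets one of the points above $0$. High in the tower, the points it meets form a tiny part of the fiber. An auxiliary function vanishing at these points and at $P$ shows that most of these meetings are shallow (Proposition \ref{prop:degree}). Since the numerator is an $\ell$-th power, this forces its primes to be small, and $h\leq\ell^{O(\nu s)}$. The construction follows the pattern of Andr\'e's algebraicity criterion \cite{And} and the arithmetic Lefschetz theorems of Bost and Charles \cite{Bos,BC}. Coverings were combined with Runge's method in the study of \eqref{eq:AP} by Levin \cite{Lev}.

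To deduce Theorem \ref{thm:box} we follow Erd\H{o}s \cite{Erd}, Pratt \cite{Pra24}, and especially Xu \cite[section 2]{Xu} in studying the smooth parts of the terms. Theorem \ref{thm:powers} implies that many smooth parts have norm $\asymp k^\nu$. Some large ideal then divides enough of them for Theorem \ref{thm:main} to apply. This makes $n$ and $d$ so small that a prime divides \eqref{eq:box} exactly once.

\section{Initial steps, and the key propositions}\label{sec:key}

We begin with two standard facts.

\begin{lemma}[Fixed exponents]\label{lem:fixed}
If $(S,B)$ is admissible, $|B|\geq5$, and $\ell$ is prime, then $(S,B)$ has finitely many $\ell$-points.
\end{lemma}
\begin{proof}
Choose distinct $b_0,\ldots,b_4\in B$. For an $\ell$-point $x$, the ratios $(x-b_i)/(x-b_0)$ have order divisible by $\ell$ at all $\fp\notin S$, so they lie in a fixed finite subgroup of $K^\times/K^{\times\ell}$. Thus $x$ lifts to a $K$-point on one of finitely many curves
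\begin{align*}
c_iy_i^\ell=(z-b_i)/(z-b_0),\qquad 1\leq i\leq4.
\end{align*}
Their genus $g$ satisfies $2g-2=\ell^4(3-5/\ell)>0$, and Faltings's theorem \cite{Fal} applies.
\end{proof}

\begin{lemma}[Splitting over discs]\label{lem:disc}
Let $\ell\geq3$ be prime, and let $Y_m\to\cdots\to Y_0=\PP^1$ be a tower in which each step is Galois with elementary abelian $\ell$-group. Suppose $Y_m\to\PP^1$ is unramified over $D_v(a,\rho)$. Then it splits over this disc if $v\nmid\ell$, and over $D_v(a,\ell^{-2m}\rho)$ if $v\mid\ell$.
\end{lemma}
\begin{proof}
Complex discs are simply connected, so let $v$ be finite. Suppose $Y_j$ splits over $D_v(a,\rho')$, where $\rho'\leq\rho$. We obtain $Y_{j+1}$ by adjoining $\ell$-th roots of functions whose zeros and poles above this disc have order divisible by $\ell$. Restrict such a function to a section. After dividing by the $\ell$-th power of a rational function of the coordinate $z$, we have an analytic unit $1+f$ with $f(a)=0$, and therefore $|f(z)|_v\leq|z-a|_v/\rho'$. The series for $(1+f)^{1/\ell}$ converges when $|f|_v<|\ell|_v^2$. Hence $Y_{j+1}$ splits over $D_v(a,|\ell|_v^2\rho')$.
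\end{proof}

The first key proposition supplies the lower bound for the height.

\begin{proposition}[Heights are large]\label{prop:lower}
Let $r\geq1$ and $\epsilon>0$, and let $\ell$ be a prime which is large in terms of $K,r,\epsilon$. Let $u_1,\ldots,u_r\in K^\times$ be multiplicatively independent, with $h(u_a)\leq H$. Let $\fm$ be the $\ell$-th power of an integral ideal prime to $\ell$, and suppose that
\begin{align*}
u_1\equiv\cdots\equiv u_r\equiv1\pmod{\fm},\qquad \log\Nm\fm\geq\epsilon\nu H.
\end{align*}
If the $u_a$ span a space of dimension at most $s$ in $K^\times/K^{\times\ell}$, then $H\gg_{r,\epsilon}\ell^{r-s}$.
\end{proposition}

The second provides the tower. Here the hypothesis that $K$ is totally real is essential to our proof.

\begin{proposition}[A tower with rational points]\label{prop:tower}
Put $T=10^4s$ and $L=12T$. Let $B_1\subset K^\times$ have $L+1$ elements, and suppose $(S,B_1\cup\{0\})$ is admissible. Let $\ell$ be a prime which is large in terms of $K$ and $S$, and let $x$ be an $\ell$-point of $(S,B_1)$. Then there is an infinite tower $\cdots\to Y_1\to Y_0=\PP^1$ of curves over $F$ such that the following hold:
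\begin{itemize}
\item $Y_m\to\PP^1$ is unramified outside $B_1$.
\item $Y_{m+1}\to Y_m$ is Galois with elementary abelian $\ell$-group, and has degree at least $\ell^{T^2}$ if $m\geq1$.
\item Every point of $Y_m$ above $0$, and some point above $x$, is $F$-rational.
\end{itemize}
\end{proposition}

The third bounds the degree of a cover in which a point above $x$ meets the fiber above $0$ too deeply.

\begin{proposition}[Degree bound]\label{prop:degree}
Let $z:Y\to\PP^1$ be a cover of degree $D$ over a number field $E$. Let $x\in E^\times$ and $h=h(x)$. Suppose every point above $0$, and some point $P$ above $x$, is $E$-rational. Suppose that for each place $v$ the cover splits over $D_v(0,\rho_v)$ and $D_v(x,\rho_v')$, where the radii lie in $(0,1]$, almost all equal $1$, and
\begin{align*}
\sum_vn_v\log\frac1{\rho_v}\leq\alpha,\qquad\sum_vn_v\log\frac1{\rho_v'}\leq2Lh
\end{align*}
for some $1\leq\alpha\leq h$ and some positive integer $L$. Put $i_v=n_v\log(1/|x|_v)$, and let $\mathcal{V}$ be the set of finite places with $\rho_v=\rho_v'=1$ and $i_v\geq20L\alpha$. If $\sum_{v\in\mathcal{V}}i_v\geq h/2$, then $D<26Lh^2$.
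\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:lower}, \ref{prop:tower}, and \ref{prop:degree}]
Write $k=|B|$, and let implied constants depend on $K,S,B$. We may take $\ell$ to be prime. By Lemma \ref{lem:fixed} and Northcott's theorem, it suffices to rule out an $\ell$-point $x$ for which both $\ell$ and $h(x)$ are sufficiently large.

For each $v\in S'$, at most one $b\in B$ satisfies $|x-b|_v<\frac12\min_{b'\neq b''}|b'-b''|_v$, where the minimum is over elements of $B$. The minimum is $1$ when $v\mid\ell$. Call $b$ \emph{good} if it satisfies none of these inequalities. There are at least $k-2s$ good elements, and computing the height of $1/(x-b)$ gives
\begin{align}\label{eq:good}
\frac1\nu\sum_{\fp\notin S'}\max(0,\ord_\fp(x-b))\log\Nm\fp=h(x)+O(1)
\end{align}
for each of them. Translating $x$ and $B$, we may assume that $0$ is a good element. Put $h=h(x)$, and let $\fm$ be the part of the numerator of $x$ supported outside $S'$. Then $\fm$ is an $\ell$-th power and $\log\Nm\fm=\nu h+O(1)$.

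Let $r=k-2s-2$, choose distinct nonzero good elements $b_1,\ldots,b_{r+1}$, and put
\begin{align*}
u_a=\frac{1-x/b_a}{1-x/b_{r+1}},\qquad1\leq a\leq r.
\end{align*}
Then $h(u_a)\leq2h$ and $u_a\equiv1\pmod\fm$. By \eqref{eq:good} and admissibility, for each $a$ there is a prime at which $u_a$ has positive order and the other $u_{a'}$ are units. So the $u_a$ are multiplicatively independent. Their orders outside $S$ are divisible by $\ell$, and $\ell$ does not divide the class number, so they lie in $\OO_S^\times K^{\times\ell}$. Proposition \ref{prop:lower}, with $H=2h$ and $\epsilon=1/3$, gives $h\gg\ell^{k-3s-2}$. In particular,
\begin{align}\label{eq:lower}
\log h\geq\tfrac12k\log\ell.
\end{align}

Now apply Proposition \ref{prop:tower} to any $L+1$ nonzero elements of $B$, and put
\begin{align*}
m=1+\Big\lceil\frac{3\log h}{T^2\log\ell}\Big\rceil,\qquad\alpha=3m\log\ell\leq6\log\ell+\frac{9\log h}{T^2}.
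\end{align*}
The degree of $Y_m\to\PP^1$ is at least $h^3>26Lh^2$. Let $\lambda_v=\ell^{-2m}$ if $v\mid\ell$, and $\lambda_v=1$ otherwise. By Lemma \ref{lem:disc} we may take
\begin{align*}
\rho_v=\lambda_v\min_{b\in B_1}\min(1,|b|_v),\qquad\rho_v'=\lambda_v\min_{b\in B_1}\min(1,|x-b|_v).
\end{align*}
The two sums in Proposition \ref{prop:degree} are then at most $2m\log\ell+O(1)\leq\alpha$ and $(L+1)h+O(\log h)\leq2Lh$, respectively, and $\alpha\leq h$ by \eqref{eq:lower}. That proposition, with $E=F$, yields $\sum_{v\in\mathcal{V}}i_v<h/2$.

Write $\Theta=20L\alpha$, and give a prime $\fp\mid\fm$ the weight $\nu^{-1}\ord_\fp(x)\log\Nm\fp$. This weight is divided equally among the $i_v$ for the fewer than $\ell$ places $v$ of $F$ above $\fp$, and these places have $\rho_v=\rho_v'=1$. So they belong to $\mathcal{V}$ if the weight is at least $\ell\Theta$. The primes of weight less than $\ell\Theta$ therefore have total weight at least $h/3$. Since $\ord_\fp(x)\geq\ell$, each of them has $\Nm\fp\leq e^{\nu\Theta}$, and there are at most $\nu e^{\nu\Theta}$ such primes. Hence $h\leq3\nu\ell\Theta e^{\nu\Theta}\leq e^{2\nu\Theta}$, that is,
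\begin{align*}
\log h\leq40\nu L\alpha\leq240\nu L\log\ell+\frac{4320\nu}{T}\log h.
\end{align*}
As $4320\nu/T<1/2$, we find $\log h\leq480\nu L\log\ell<10^8\nu s\log\ell$. This contradicts \eqref{eq:lower}.
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

Fix $\delta\in G_K$ such that $\omega(\delta)$ generates $\F_\ell^\times$. It acts on the set of $\tau=(\tau_1,\ldots,\tau_r)$ with $\tau_a^\ell=u_a$ by an affine map with linear part $\omega(\delta)\neq1$, so we may choose such a $\tau$ fixed by $\delta$. The map $\sigma\mapsto\sigma\tau/\tau$ identifies $\Gal(F(\tau)/F)$ with a subgroup $W$ of $\mu_\ell^r$, and $|W|\leq\ell^s$.

Let $v$ be a place of $F(\tau)$ dividing $\fm$, and let $|\fm|_v$ be the absolute value of a local generator of $\fm$. The $\ell$-th roots of unity are distinct modulo $v$, so there is a unique $\xi(v)\in\mu_\ell^r$ with
\begin{align}\label{eq:close}
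|\tau_a-\xi_a(v)|_v\leq|\fm|_v,\qquad1\leq a\leq r.
\end{align}
Let $Z$ be the set of all the $\xi(v)$, and define a measure on $Z$ by
\begin{align*}
\lambda(A)=\sum_{\xi(v)\in A}n_v\log(1/|\fm|_v).
\end{align*}
Its total mass is $\nu^{-1}\log\Nm\fm\geq\epsilon H$. We have $\xi(\sigma v)=\xi(v)^{\omega(\sigma)}\tau/\sigma\tau$ for $\sigma\in G_K$. Thus $Z$ and $\lambda$ are invariant under the group generated by the translations by $W$ and the maps $\xi\mapsto\xi^a$ with $a\in\F_\ell^\times$, and each prime $\fp\mid\fm$ contributes a single orbit of this group. A prime of $F$ not dividing $\ell$ has norm greater than $\ell$, and all the places above it give the same coset of $W$. Since $\fm$ is an $\ell$-th power and $[F:\Q]<\nu\ell$, it follows that
\begin{align}\label{eq:coset}
\lambda(\xi W)\geq\nu^{-1}\log\ell\qquad(\xi\in Z).
\end{align}

If $\fm$ has $f$ distinct prime factors, then $\nu(H+\log2)\geq\nu h(u_1-1)\geq f\ell\log2$. Hence $H\gg f\ell\geq\ell$. Also $|Z|\leq f\ell^{s+1}$. It therefore suffices to prove
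\begin{align}\label{eq:Z large}
|Z|\gg_{r,\epsilon}\ell^r,
\end{align}
which we do by induction on $r$. The number $s$ plays no further role.

Put $J=4(r+1)\nu$. Let $\rho$ be a large integer, to be chosen in terms of $r,\nu,\epsilon$, and put $\eta=(4J)^{-1}(2\rho+1)^{-r}$. Call $g\in\Z^r$ \emph{short} if $0<\|g\|\leq\rho$, and write $\zeta^g=(\zeta^{g_1},\ldots,\zeta^{g_r})$ for $\zeta\in\mu_\ell$. For short $g$, let $Z_g$ be the set of $\xi\in Z$ such that $\xi\zeta^g\in Z$ for at least $\eta\ell$ values of $\zeta\in\mu_\ell$. Let $Z_0$ consist of the points of $Z$ lying in no $Z_g$. All these sets are unions of orbits.

\begin{lemma}\label{lem:Z0}
We have $\lambda(Z_0)\ll_r H/\rho+\log\ell$.
\end{lemma}
\begin{proof}
We may assume $Z_0$ is nonempty. Embed $\overline{K}$ in $\mathbb{C}$, and let $\zeta_0=e^{2\pi i/\ell}$. Let $Z'$ be the set of $\xi\in Z_0$ such that $\xi\zeta_0^g\notin Z$ for all short $g$. It is a union of cosets of $W$.

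For $\xi\in Z_0$ and $a\in\F_\ell^\times$, we have $\xi^a\zeta_0^g\in Z$ if and only if $\xi(\zeta_0^{1/a})^g\in Z$. So $\xi^a\notin Z'$ for at most $(2\rho+1)^r\eta\ell\leq(\ell-1)/(2J)$ values of $a$. By invariance, $\lambda(Z_0\setminus Z')\leq\lambda(Z_0)/(2J)$, and the set
\begin{align*}
Z''=\{\xi\in Z_0:\xi^j\in Z'\text{ for }1\leq j\leq J\}
\end{align*}
has $\lambda(Z'')\geq\lambda(Z_0)/2$.

We next interpolate on $Z'$. Put $D=\lceil3r\ell/\rho\rceil$, and consider the Fej\'er kernel
\begin{align*}
\mathcal{K}(X)=\prod_{a=1}^r\frac1{D^2}\sum_{0\leq i,i'<D}X_a^{i-i'}.
\end{align*}
Fix $\xi\in Z'$. Write each $\xi'\in Z'$ as $\xi\zeta_0^g$ with $\|g\|<\ell/2$, and let $p$ be an integer vector nearest to $g/\rho$. By the definition of $Z'$, distinct $\xi'$ give distinct $p$. Since $|g_a|\geq\rho|p_a|/2$, we have $0\leq\mathcal{K}(\xi'/\xi)\leq\prod_{p_a\neq0}(3rp_a)^{-2}$. Therefore
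\begin{align*}
\sum_{\xi'\neq\xi}\mathcal{K}(\xi'/\xi)\leq\Big(1+\frac{\pi^2}{27r^2}\Big)^r-1<1=\mathcal{K}(1),
\end{align*}
and the matrix $(\mathcal{K}(\xi'/\xi))_{\xi,\xi'\in Z'}$ is invertible. So every function on $Z'$ is a linear combination of the monomials $X^e$ with $\|e\|\leq D$. Let $\Lambda$ be the lattice of $e\in\Z^r$ for which $X^e$ is trivial on $W$. Averaging over $W$, we see that every function on $Z'/W$ is a combination of the $X^e$ with $e\in\Lambda$ and $\|e\|\leq D$. Moreover $[\Z^r:\Lambda]=|W|\leq|Z'|\leq(2D+1)^r$, so by the pigeonhole principle there is a nonzero $e_0\in\Lambda$ with $\|e_0\|\leq2D+1$.

Let $q=|Z'/W|$. Form the matrix whose columns are indexed by the $e\in\Lambda$ with $\|e\|\leq4JD$, and whose rows are $(\xi^e)_e$ for $\xi\in Z'/W$ and $(\tau^{je})_e$ for $1\leq j\leq J$. We claim its $q+J$ rows are independent. Apply a linear relation among them to the Laurent polynomials
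\begin{align*}
X^e\prod_{j=1}^J(X^{e_0}-\tau^{je_0}),\qquad e\in\Lambda,\ \|e\|\leq D.
\end{align*}
The product vanishes at each $\tau^j$. It vanishes nowhere on $Z'$, because $\tau^{e_0}$ is not a root of unity. So the first $q$ coefficients of the relation are zero. The others are then zero as well, since the numbers $\tau^{je_0}$ are distinct. This proves the claim.

Let $\mathcal{D}$ be a nonzero minor of order $q+J$. If $\xi(v)\in Z''$, then all entries are $v$-adic units, and by \eqref{eq:close} the row of $\tau^j$ is congruent modulo $\fm$ to the row of $\xi(v)^j$. Hence $|\mathcal{D}|_v\leq|\fm|_v^J$. At all other places we expand $\mathcal{D}$ and use the triangle inequality. Since $h(\tau_a)\leq H/\ell$, the product formula gives
\begin{align*}
\tfrac12J\lambda(Z_0)\leq J\lambda(Z'')\leq\log(q+J)!+O_r(DH/\ell).
\end{align*}
We have $q+J\leq\ell^{r+1}$, and $q\log\ell\leq\nu\lambda(Z_0)$ by \eqref{eq:coset}. Thus $\log(q+J)!\leq\frac14J\lambda(Z_0)+O_r(\log\ell)$, and the lemma follows.
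\end{proof}

Since $H\gg\ell$, we may fix $\rho$ so that $\lambda(Z_0)\leq\epsilon H/2$ for all large $\ell$. Then $\lambda(Z_g)\gg_{r,\epsilon}H$ for some short $g$. If $r=1$, then $|Z|\geq\eta\ell$ because $Z_g$ is nonempty, and \eqref{eq:Z large} holds.

If $r>1$, fix a basis $e_1,\ldots,e_{r-1}$ of the integer vectors orthogonal to $g$, and put $\phi(X)=(X^{e_1},\ldots,X^{e_{r-1}})$. The coordinates of $\phi(u)$ are multiplicatively independent, are congruent to $1$ modulo $\fm$, and have height $O_{r,\epsilon}(H)$. Let $\fm'$ be the part of $\fm$ supported on the primes whose orbits lie in $Z_g$, so that $\log\Nm\fm'=\nu\lambda(Z_g)$. The set of torsion points attached to $\phi(\tau)$ and $\fm'$ is $\phi(Z_g)$, and by induction it has $\gg_{r,\epsilon}\ell^{r-1}$ elements. Each fiber of $\phi$ which meets $Z_g$ contains at least $\eta\ell$ points of $Z$. This proves \eqref{eq:Z large}, and with it Proposition \ref{prop:lower}. \qed

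\section{The tower}\label{sec:tower}

In this section we prove Proposition \ref{prop:tower}, and we keep its hypotheses. The following lemma collects the arithmetic input. Write $\kappa_w=\dim H^1(G_{S'},\F_\ell(w))$.

\begin{lemma}\label{lem:cohomology}
We have $\dim H^1(G_{S'},\Q_\ell(w))\leq2s$ for all $w\geq1$. Furthermore, $\kappa_1\leq2s$, and $\kappa_w\leq s+w^2$ for even $w\geq2$.
\end{lemma}
\begin{proof}
For $w=1$, both dimensions equal $|S'|-1$ by Kummer theory, since $\ell$ is odd and prime to the class number. For $w\geq2$, the dimension over $\Q_\ell$ is $\nu$ or $0$ according as $w$ is odd or even, by a theorem of Soul\'e \cite{Sou}.

Now let $w\geq2$ be even, and let $c_w$ be the order of $H^0(K,\Q/\Z(w))$. The number $c_w\zeta_K(1-w)$ is a nonzero integer \cite{DR}. As a consequence of the main conjecture of Iwasawa theory, Wiles \cite[Theorem 1.6]{Wil} proved that its $\ell$-part is the order of $H^1(\OO_K[1/\ell],\Q_\ell/\Z_\ell(w))$. Now $c_w$ divides $(\Nm\fp^w-1)(\Nm\mathfrak{q}^w-1)$ for any $\fp\mid2$ and $\mathfrak{q}\mid3$, so the functional equation gives $\log|c_w\zeta_K(1-w)|\ll w\log w$. The exact sequence for multiplication by $\ell$ yields
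\begin{align*}
\dim H^1(\OO_K[1/\ell],\F_\ell(w))\leq1+O\Big(\frac{w\log w}{\log\ell}\Big)\leq w^2.
\end{align*}
Allowing ramification at a prime of $S$ increases the dimension by at most one, since the maximal pro-$\ell$ quotient of its inertia group is procyclic.
\end{proof}

Let $U=\PP^1\setminus B_1$, and let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(U_{\overline K},0)$. It is free of rank $L$, and is generated by generators $\gamma_b$ of inertia groups at the points $b\in B_1$. The rational base point gives an action of $G_K$ on $\Pi$, with $\Pi^{\mathrm{ab}}\cong\Z_\ell(1)^L$. The points of $B_1\cup\{0\}$ remain distinct modulo each $\fp\notin S$, so the action factors through $G_{S'}$ by Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA}.

Let $\Gamma$ be the quotient of $\Pi$ by the relations
\begin{align*}
\gamma_b^\ell=1\quad(b\in B_1),\qquad\sigma(\gamma)=\gamma\quad(\sigma\in G_F,\ \gamma\in\Pi).
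\end{align*}
Then $G_K$ acts on $\Gamma$ through $\Delta$. Let $I$ be the augmentation ideal of $\mathcal{A}=\F_\ell[[\Pi]]$, and define the \emph{degree} of $y\in\Pi$ to be the largest $j$ with $y-1\in I^j$. From now on $t=1/T$, so that $Lt=12$.

\begin{lemma}\label{lem:relations}
The kernel of $\Pi\to\Gamma$ is the closed normal subgroup generated by a set $\mathcal{R}\subset\Phi(\Pi)$ with $\sum_{y\in\mathcal{R}}t^{\deg y}\leq1$.
\end{lemma}
\begin{proof}
We use a weight argument, as in \cite{HM}. Let $\Pi=C^1\supset C^2\supset\cdots$ be the lower central series. Let $\mathcal{G}$ be the image of $G_K$ in $\operatorname{Aut}\Pi$, and let $\mathcal{G}^w$ be the subgroup acting trivially on $\Pi/C^{w+1}$. The cyclotomic character $\chi$ identifies $\mathcal{G}/\mathcal{G}^1$ with $\Z_\ell^\times$. We have $[\mathcal{G}^i,\mathcal{G}^j]\subset\mathcal{G}^{i+j}$, and $\mathcal{G}^w/\mathcal{G}^{w+1}$ embeds in $\operatorname{Hom}(\Pi^{\mathrm{ab}},C^{w+1}/C^{w+2})$. So it is isomorphic to $\Z_\ell(w)^{g_w}$ for some $g_w$.

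Choose $\sigma_0\in\mathcal{G}$ with $\chi(\sigma_0)=1+\ell$. The group $\mathcal{N}=\mathcal{G}^1/\mathcal{G}^{w+1}$ is a nilpotent $\ell$-adic Lie group. Its Lie algebra $\mathfrak{n}$ is graded by the eigenvalues $(1+\ell)^j$ of $\sigma_0$, for $1\leq j\leq w$, and its part of degree $w$ has dimension $g_w$. The group $\Z_\ell^\times$ has no cohomology with coefficients in $\Q_\ell(j)$, so inflation and restriction give
\begin{align*}
\operatorname{Hom}_{\mathcal{G}}(\mathcal{N},\Q_\ell(j))\cong H^1(\mathcal{G}/\mathcal{G}^{w+1},\Q_\ell(j))\hookrightarrow H^1(G_{S'},\Q_\ell(j)).
\end{align*}
The left side is dual to the degree $j$ part of $\mathfrak{n}/[\mathfrak{n},\mathfrak{n}]$. By Lemma \ref{lem:cohomology}, $\mathfrak{n}$ needs at most $2s$ generators in each degree. Counting words in these generators, we get $g_w\leq2s(2s+1)^{w-1}\leq(3s)^w$.

The image of $G_F$ is topologically generated by $\sigma_0$ and by $g_w$ elements of $\mathcal{G}^w$ for each $w\geq1$. It is enough to impose the relations $\sigma(\gamma)\gamma^{-1}=1$ for these $\sigma$ and for $L$ free generators $\gamma$. These relators lie in $\Phi(\Pi)$ for $\sigma=\sigma_0$, and in $C^{w+1}$ for $\sigma\in\mathcal{G}^w$. Including the $\gamma_b^\ell$, we obtain
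\begin{align*}
\sum_{y\in\mathcal{R}}t^{\deg y}&\leq(L+1)t^\ell+Lt^2+Lt\sum_{w\geq1}(3st)^w\leq1.\qedhere
\end{align*}
\end{proof}

We have a surjection $\pi_1(U_K,0)\to\Gamma\rtimes\Delta$. The point $x$ therefore gives a homomorphism $\varphi:G_K\to\Gamma\rtimes\Delta$, well defined up to conjugation by $\Gamma$, which lifts the natural map to $\Delta$. Put $\Gamma_x=\varphi(G_F)$. By the Schur-Zassenhaus theorem we may conjugate so that the image of $\varphi$ is $\Gamma_x\rtimes\Delta$.

\begin{lemma}\label{lem:Gamma x}
The multiplicity of $\omega^w$ in $\Gamma_x/\Phi(\Gamma_x)$ is at most $\kappa_w$.
\end{lemma}
\begin{proof}
Let $\fp\notin S'$. By the specialization theorem, the covers of $U_F$ defined by finite quotients of $\Gamma$ extend to \'etale covers of $\PP^1\setminus B_1$ over the strict henselization at $\fp$. By Abhyankar's lemma, the image under $\varphi$ of inertia at $\fp$ is trivial unless $e=\ord_\fp(x-b)>0$ for some $b\in B_1$, and in that case it is generated by a conjugate of $\gamma_b^e$ (see \cite{Bec}). But $\ell\mid e$, and $\gamma_b^\ell=1$ in $\Gamma$. So $\varphi$ factors through $G_{S'}$, and inflation embeds
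$\operatorname{Hom}_\Delta(\Gamma_x,\F_\ell(w))=H^1(\Gamma_x\rtimes\Delta,\F_\ell(w))$ in $H^1(G_{S'},\F_\ell(w))$.
\end{proof}

We have no useful bound for $\kappa_w$ when $w>1$ is odd. The next lemma does without one. It is a version of the weighted Schreier inequality for Golod-Shafarevich groups (see \cite{Ers}) which keeps track of parity.

\begin{lemma}\label{lem:GS}
Let $\Gamma'$ be an open $\Delta$-stable subgroup with $\Gamma_x\subset\Gamma'\subset\Gamma_x\Phi(\Gamma)$. Then $\Gamma'/\Gamma_x\Phi(\Gamma')$ has dimension at least $T^2$ over $\F_\ell$.
\end{lemma}
\begin{proof}
For a finite-dimensional space $V$ with a decreasing filtration, write $V(t)=\sum_jt^j\dim\gr_jV$, and let $V^+(t)$ and $V^-(t)$ be the sums over even and odd $j$. These are additive when subspaces and quotients are given the induced filtrations. If $V\to V'$ is a surjection which respects filtrations, then $V'(t)\leq V(t)$, since $t<1$.

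Let $M=\F_\ell[\Gamma'\backslash\Gamma]$, a right $\mathcal{A}$-module filtered by the $MI^j$. We first show that
\begin{align}\label{eq:odd part}
M^-(t)\geq M(t)/3.
\end{align}
Let $G$ be the finite quotient of $\Gamma$ which acts faithfully on $M$, and let $G'$ be the image of $\Gamma'$. By the theorem of Jennings and Quillen \cite{Qui}, $\gr\F_\ell[G]$ is the restricted enveloping algebra $u(\mathfrak{l})$ of the graded Lie algebra $\mathfrak{l}$ attached to the Zassenhaus filtration of $G$. The induced filtration on $G'$ defines a restricted subalgebra $\mathfrak{l}'$. Now $\gr M$ is a quotient of $u(\mathfrak{l})/\mathfrak{l}'u(\mathfrak{l})$, and by the Poincar\'e-Birkhoff-Witt theorem both have dimension $[G:G']$. Hence
\begin{align*}
M(t)=\prod_{j\geq1}(1+t^j+\cdots+t^{(\ell-1)j})^{m_j},\qquad m_j=\dim\mathfrak{l}_j/\mathfrak{l}_j',
\end{align*}
as polynomials in $t$. Here $m_1=\dim\Gamma/\Gamma_x\Phi(\Gamma)$. Since $\Gamma/\Phi(\Gamma)\cong\F_\ell(1)^L$, Lemmas \ref{lem:cohomology} and \ref{lem:Gamma x} give $m_1\geq L-2s$. Replacing $t$ by $-t$ leaves each factor positive and no larger, and multiplies the factor with $j=1$ by at most $1-t$. So $M(-t)\leq(1-t)^{m_1}M(t)\leq e^{-11}M(t)$, which proves \eqref{eq:odd part}.

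Let $Q=M\otimes_{\mathcal{A}}I$, filtered by the images of the $M\otimes I^j$. As $I$ is a free left $\mathcal{A}$-module on $L$ generators of degree one, we have $Q^+(t)=LtM^-(t)$. Lift $\Delta$ to a subgroup of $\mathcal{G}$. It acts on $Q$, and acts on $\gr_jQ$ by $\omega^j$, because $\gr_jQ$ is a quotient of $I^j/I^{j+1}$.

Let $\partial:Q\to M$ be multiplication, and let $\Pi'$ be the preimage of $\Gamma'$ in $\Pi$. By Shapiro's lemma, $y\mapsto1\otimes(y-1)$ identifies $\Pi'/\Phi(\Pi')$ with $H_1(\Pi,M)=\ker\partial$. A relator $y\in\mathcal{R}$ acts trivially on $M$, so its conjugate $\gamma y\gamma^{-1}$ is sent to $\Gamma'\gamma\otimes(y-1)$. Therefore
\begin{align*}
V:=\Gamma'/\Phi(\Gamma')\cong(\ker\partial)/Q',\qquad Q'=\sum_{y\in\mathcal{R}}M\otimes(y-1),
\end{align*}
compatibly with $\Delta$. Give $V$ the induced filtration, which begins in degree one. Lemma \ref{lem:relations} shows that $Q'(t)\leq M(t)$. Also $Q/\ker\partial\cong MI$ as filtered spaces. By \eqref{eq:odd part},
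\begin{align*}
V^+(t)\geq LtM^-(t)-2M(t)\geq2M(t)\geq2.
\end{align*}

Let $V_x$ be the image of $\Gamma_x$ in $V$. For $1\leq w\leq\ell-1$, its $\omega^w$-eigenspace has dimension at most $\kappa_w$, and contributes only in positive degrees congruent to $w$ modulo $\ell-1$. Since $\ell-1$ is even, Lemma \ref{lem:cohomology} gives
\begin{align*}
V_x^+(t)\leq\sum_{w\geq2}(s+w^2)t^w<1.
\end{align*}
Thus $(V/V_x)^+(t)\geq1$. Each dimension contributes at most $t^2$ to this sum, so $\dim V/V_x\geq T^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Put $\Gamma_0=\Gamma$ and $\Gamma_{m+1}=\Gamma_x\Phi(\Gamma_m)$. These subgroups are open and $\Delta$-stable. Each $\Gamma_m/\Gamma_{m+1}$ is elementary abelian, and by Lemma \ref{lem:GS} it has rank at least $T^2$ when $m\geq1$. The map $\pi_1(U_F,0)\to\Gamma$ is surjective on the geometric fundamental group, so $\Gamma_m$ defines a geometrically connected \'etale cover of $U_F$. Let $Y_m$ be its smooth completion. The group $G_F$ acts trivially on the fiber above $0$. It acts on the fiber $\Gamma/\Gamma_m$ above $x$ through $\Gamma_x\subset\Gamma_m$, and so has a fixed point there.
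\end{proof}

\section{Proof of Proposition \ref{prop:degree}}\label{sec:degree}

Assume for contradiction that $D\geq26Lh^2$. For $v\in\mathcal{V}$ the discs $D_v(0,1)$ and $D_v(x,1)$ coincide, and the section through $P$ passes through a point $Q_v$ above $0$. Let $\mathcal{Q}$ be the set of these points. Since $\sum_{v\in\mathcal{V}}i_v\leq h$, we have $|\mathcal{Q}|\leq h/(20L)$.

Choose a basis $f_1,\ldots,f_D$ of $E(Y)$ over $E(z)$ consisting of functions integral over $\OO_E[z]$. Let $N$ tend to infinity, with everything else fixed; implied constants in this proof may depend on all the fixed data. We look for a nonzero function
\begin{align*}
\Psi=\sum_{j=1}^D\sum_{0\leq a<N}c_{j,a}z^af_j,\qquad c_{j,a}\in E,
\end{align*}
which vanishes to order at least $N$ at $P$, and to order at least $12LN$ at each point of $\mathcal{Q}$.

We expand in powers of $z-x$ at $P$, and in powers of $z$ at the points of $\mathcal{Q}$. All coefficients lie in $E$, since the points are rational. Above our two discs the $f_j$ are bounded by constants $C_v\geq1$, and we may take $C_v=1$ if $v$ is finite and $|x|_v\leq1$. Let $\varepsilon_v$ be $2$ at archimedean places and $1$ elsewhere. By Cauchy's inequality, the $i$-th coefficient of $z^af_j$ has absolute value at most
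\begin{align}\label{eq:cauchy}
C_v\big(\varepsilon_v\max(1,|x|_v)\big)^N(\rho_v')^{-i}\ \text{ at }P,\qquad C_v\rho_v^{-i}\ \text{ at }Q\in\mathcal{Q}.
\end{align}
So we have at most $N(1+12L|\mathcal{Q}|)\leq2hN$ linear equations in $DN$ unknowns, each of height at most $12LhN+O(1)$. Siegel's lemma over $E$ \cite[section 2.9]{BG} gives a nonzero solution with
\begin{align*}
h(c)\leq\frac{2h}{D-2h}\cdot12LhN+O(\log N)\leq N+O(\log N).
\end{align*}

For $v\in\mathcal{V}$, the restriction of $\Psi$ to the section through $P$ is a power series in $z$ with coefficients bounded by $\|c\|_v$. It is divisible by $z^a(z-x)^b$, where $a=\ord_{Q_v}\Psi$ and $b=\ord_P\Psi$, and the quotient obeys the same bound. So the leading coefficients of $\Psi$ have absolute value at most
\begin{align}\label{eq:schwarz}
\|c\|_v|x|_v^a\ \text{ at }P,\qquad\|c\|_v|x|_v^b\ \text{ at }Q_v.
\end{align}

Let $R$ be the least of the numbers $\ord_P\Psi$ and $(12L)^{-1}\ord_Q\Psi$ for $Q\in\mathcal{Q}$. Then $N\leq R<\infty$. Suppose first that $\ord_P\Psi=R$. Apply the product formula to the leading coefficient at $P$, using \eqref{eq:schwarz} at the places of $\mathcal{V}$ and \eqref{eq:cauchy} elsewhere. This gives
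\begin{align*}
0&\leq h(c)+N(h+\log2)+2LhR-12LR\sum_{v\in\mathcal{V}}i_v+O(\log N)\\
&\leq(3h-4Lh)R+O(\log N),
\end{align*}
which is false for large $N$. Otherwise $\ord_{Q_v}\Psi=12LR$ for some $v\in\mathcal{V}$. We treat the leading coefficient at $Q_v$ in the same way, using \eqref{eq:schwarz} only at $v$, and find
\begin{align*}
0\leq h(c)+12LR\alpha-Ri_v+O(\log N)\leq(1-8L\alpha)R+O(\log N).
\end{align*}
This is also false for large $N$. \qed

\section{The proofs of Theorems \ref{thm:box}, \ref{thm:ES}, and \ref{thm:powers}}\label{sec:applications}

For $k\geq\exp(10^{10}\nu^2)$, let $B_k=\{0,-1,\ldots,1-k\}$, and let $S_k$ consist of the archimedean places and the places above the primes less than $k$. This pair is admissible and $|S_k|\leq2\nu k/\log k$. By Theorem \ref{thm:main}, its $\ell$-points for all $\ell\geq2$ form a finite set $\mathcal{X}_k$.

\begin{proof}[Proof of Theorem \ref{thm:ES}]
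In the case of \eqref{eq:AP}, put $x=n/d$. Let $\mathfrak{d}$ be the denominator ideal of $x$. The ideals $(x+i)\mathfrak{d}$ are integral and prime to $\mathfrak{d}$, and for either equation their product over $0\leq i<k$ is an $\ell$-th power. A prime outside $S_k$ divides at most one of them, so $x\in\mathcal{X}_k$. The product is not the unit ideal, since otherwise the polynomial $\Nm_{K/\Q}(x+i)$, of degree $\nu$ in $i$, would take the values $\pm1/\Nm\mathfrak{d}$ at $k>2\nu$ points. So each $x$ allows only finitely many $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:powers}]
Fix $k$ as above, and write the terms of the progression as $d(x+i)$ for $0\leq i<k_1$. If one of $k$ consecutive numbers $x+i$ has positive order at some $\fp\notin S_k$, then the others have order zero. By the hypothesis on ratios, the positive order is divisible by $\ell$. Hence $x+j\in\mathcal{X}_k$ for $0\leq j\leq k_1-k$, which is impossible if $k_1=k+|\mathcal{X}_k|$.
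\end{proof}

We turn to Theorem \ref{thm:box}. We use the following consequence of \cite[Theorem 1.1]{OAI}: for fixed $k_1\geq3$, a subset of $\{1,\ldots,N\}$ with no nonconstant $k_1$-term progression has
\begin{align}\label{eq:szemeredi}
O_{k_1}\big(N/(\log2N)^3\big)
\end{align}
elements. (The bound proved there is $O(N\exp(-c(\log N)^\varepsilon))$, with $c,\varepsilon>0$ depending on $k_1$.)

Assume \eqref{eq:box} holds with $k$ large, and put $X=k^\nu$. Implied constants now depend only on $K$ and the basis. View $K$ inside $\mathbb{R}^\nu$. All successive minima of a nonzero ideal $\fa$ are $\asymp\Nm\fa^{1/\nu}$. So if $Y=X/\Nm\fa\gg1$, then each residue class modulo $\fa$ meets $\mathcal{B}_k$ in $Y+O(Y^{1-1/\nu})$ points, and these are covered by $O(Y^{1-1/\nu})$ arithmetic progressions of length $O(Y^{1/\nu})$.

Choose $c\geq1$ so that differences of elements of $\mathcal{B}_k$ have norm at most $cX$ in absolute value. An ideal dividing both $n+\beta d$ and $n+\beta'd$ divides $\beta-\beta'$. We may therefore factor
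\begin{align*}
(n+\beta d)=\fa_\beta\mathfrak{t}_\beta^\ell,
\end{align*}
where the primes dividing $\fa_\beta$ have norm at most $cX$, and those dividing $\mathfrak{t}_\beta$ have larger norm. The next lemma is the analogue of \cite[Lemma 2.1]{Xu}.

\begin{lemma}[Size of the smooth parts]\label{lem:mass}
There are $A\ll1$ and $\mathcal{I}\subset\mathcal{B}_k$ with $|\mathcal{I}|\geq X/2$ such that $X/A\leq\Nm\fa_\beta\leq AX$ for all $\beta\in\mathcal{I}$.
\end{lemma}
\begin{proof}
For each prime of norm at most $cX$, delete one $\beta$ for which the order of $\fa_\beta$ at that prime is maximal. The remaining set $\mathcal{J}$ has $X-O(X/\log X)$ elements. If $\beta\in\mathcal{J}$ and $\fp^j\mid\fa_\beta$, then $\fp^j$ divides two terms, so $\Nm\fp^j\leq cX$. By the estimates of Chebyshev and Mertens in $K$,
\begin{align*}
\sum_{\beta\in\mathcal{J}}\log\Nm\fa_\beta&\leq\sum_{\Nm\fp^j\leq cX}\log\Nm\fp\,\bigg(\frac X{\Nm\fp^j}+O\Big(\Big(\frac X{\Nm\fp^j}\Big)^{1-1/\nu}\Big)\bigg)\\
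&=X\log X+O(X).
\end{align*}
Hence $\sum_{\beta\in\mathcal{J}}\log(\Nm\fa_\beta/X)\leq O(X)$.

It remains to control the negative terms. Fix $\fa$ with $Y=X/\Nm\fa\geq1$. The $\beta$ with $\fa_\beta=\fa$ lie in one class modulo $\fa$, and contain no $k_1$-term progression by Theorem \ref{thm:powers}. By \eqref{eq:szemeredi} there are $\ll Y/(\log2Y)^3$ of them. Summing over $\fa$, we find that for $j\geq0$ there are $\ll X/(j+1)^3$ indices with $2^j\leq X/\Nm\fa_\beta<2^{j+1}$. So the negative terms contribute $O(X)$, and $\sum_{\beta\in\mathcal{J}}|\log(\Nm\fa_\beta/X)|\ll X$. The lemma follows.
\end{proof}

\begin{lemma}[A large common divisor]\label{lem:divisor}
Let $C\geq1$, and let $k$ be large in terms of $C$. Then there are an integer $2\leq M\ll_C1$ and an ideal $\fg$ with $\Nm\fg\geq X/(AM)$ such that $\fg\mid\fa_\beta$ for more than $CM/\log M$ elements $\beta\in\mathcal{I}$.
\end{lemma}
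\begin{proof}
Let $M_0$ be a large power of two, and count the pairs $(\beta,\mathfrak{e})$ with $\beta\in\mathcal{I}$, $\mathfrak{e}\mid\fa_\beta$, and $1<\Nm\mathfrak{e}\leq M_0$. Each ideal occurs as $\fa_\beta$ for $O(1)$ elements $\beta\in\mathcal{I}$. By the Tur\'an-Kubilius inequality, all but $O(X/\log\log M_0)$ ideals of norm at most $AX$ have at least $\frac12\log\log M_0$ distinct prime factors of norm at most $M_0^{1/2}$. Taking $\mathfrak{e}$ to be a product of two of these, we get $\gg X(\log\log M_0)^2$ pairs.

On the other hand, let $M=2^j$ and $M/2<\Nm\mathfrak{e}\leq M$. Then $\fg=\fa_\beta\mathfrak{e}^{-1}$ has norm between $X/(AM)$ and $2AX/M$, so there are $O(X/M)$ choices for it. If the conclusion failed for all $M\leq M_0$, the number of pairs would be $\ll CX\sum_{2\leq2^j\leq M_0}1/j\ll CX\log\log M_0$. This is a contradiction when $M_0$ is large in terms of $C$.
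\end{proof}

\begin{lemma}[Solutions are small]\label{lem:small}
We have $|\Nm_{K/\Q}(d)|\ll1$, and all conjugates of $n/d$ are $O(k)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:divisor}, with $C$ to be chosen. Let $\mathcal{C}$ be the set of $\beta\in\mathcal{I}$ with $\fg\mid\fa_\beta$, and fix $\beta_0\in\mathcal{C}$. A shortest nonzero vector $g\in\fg$ has all its conjugates of size $\asymp\Nm\fg^{1/\nu}$, and $(g)=\fg\mathfrak{c}$ with $\Nm\mathfrak{c}\ll1$. Put
\begin{align*}
x=\frac{n/d+\beta_0}{g},\qquad B=\Big\{\frac{\beta_0-\beta}{g}:\beta\in\mathcal{C}\Big\}.
\end{align*}
For distinct $\beta,\beta'\in\mathcal{C}$, the integral ideals $\mathfrak{c}$, $(\beta-\beta')\fg^{-1}$, and $\fa_\beta\fg^{-1}$ have norm at most $C_1M$, where $C_1\ll1$. Let $S$ consist of the archimedean places and the primes of norm at most $C_1M$. Then $(S,B)$ is admissible. If $b\in B$ corresponds to $\beta$, then
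\begin{align*}
(x-b)=\mathfrak{t}_\beta^\ell\cdot\fa_\beta\fg^{-1}\cdot\mathfrak{c}^{-1}(d)^{-1}.
\end{align*}
As $\mathfrak{t}_\beta$ is prime to $d$, we see that $x$ is an $\ell$-point of $(S,B)$.

We have $|S|\ll M/\log M$ with a constant independent of $C$, so we may fix $C$ such that $|B|\geq10^9\nu|S|$. Then $M\ll1$. The elements of $B$ lie in $\mathfrak{c}^{-1}$ and have bounded conjugates, so there are $O(1)$ possibilities for $(S,B)$. By Theorem \ref{thm:main}, $x$ lies in a finite set which is independent of $k$ and $\ell$. Now $n/d=gx-\beta_0$, and $g$ and $\beta_0$ are algebraic integers with conjugates $O(k)$. So $n/d$ has conjugates $O(k)$, and its denominator ideal $(d)$ has bounded norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
Suppose there is a sequence of solutions with $k\to\infty$. Multiplying $n$ and $d$ by a unit does not change the ideals generated by the terms, and leaves all the terms in one orthant of $\mathbb{R}^\nu$. By Lemma \ref{lem:small} we may thus pass to a subsequence along which $d$, the class of $n$ modulo $d$, and the orthant are fixed, and $n/k$ tends to some $\xi\in\mathbb{R}^\nu$. The parallelepiped
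\begin{align*}
\Omega=\{\xi+d(t_1\theta_1+\cdots+t_\nu\theta_\nu):0\leq t_j\leq1\}
\end{align*}
lies in the closure of that orthant. The function $\sum_j\log|y_j|$ is strictly concave on the orthant, so $|y_1\cdots y_\nu|$ attains its maximum on $\Omega$ at a single point $\xi_0$, whose coordinates are nonzero.

By the prime number theorem of Hecke and Mitsui \cite{Mit}, for any open ball $\mathcal{U}\subset\mathbb{R}^\nu$ and all large $k$ the set $k\mathcal{U}$ contains a prime element of $\OO_K$ in any given reduced class modulo $d$. If the closure of $\mathcal{U}$ lies in the interior of $\Omega$ and $k$ is large, then every element of $k\mathcal{U}$ congruent to $n$ modulo $d$ is a term of the product. We may therefore choose prime terms $\varpi_k$ with $\varpi_k/k\to\xi_0$.

The product generates a perfect power, so $\varpi_k$ divides another term $\varpi_k'$. The norm of $\varpi_k'$ is at least that of $\varpi_k$ in absolute value, which forces $\varpi_k'/k\to\xi_0$. The algebraic integers $\varpi_k'/\varpi_k$ then tend to $1$ in $\mathbb{R}^\nu$, and so equal $1$ for large $k$. This is impossible, because the terms are distinct.
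\end{proof}

\end{document}
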